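\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nv}{\mathrm{N}v}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Effective bounds for generalized Fermat equations over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
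Let $K$ be any number field. We make the finiteness theorem of Darmon and Granville effective over $K$ for an infinite family of equations
$$x^n-y^n=Cz^\ell .$$
If $n/\varphi(n)$ is large enough and the prime $\ell$ lies in an explicit range, then every primitive solution satisfies $h(x/y)<\exp(n^4)$. The bound is unconditional, and $C$ enters the hypotheses only through its number of prime factors. The proof combines the Golod--Shafarevich inequality with the arithmetic Hodge index theorem.

As a first application, we prove the effective Mordell conjecture over $K$ for the Fermat curves of degree $m\ell$, where $m$ depends only on $[K:\Q]$ and $\ell$ is any prime beyond an explicit bound. As a second application, we bound the coprime integer solutions of $x^2+y^{2\ell}=z^n$ for infinitely many signatures.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field. This paper is concerned with the generalized Fermat equation
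\begin{equation}\label{E:main}
x^n-y^n=Cz^\ell,
\end{equation}
where $C\in\calO_K$ is non-zero, $n$ is a positive integer and $\ell$ is a prime. A solution $(x,y,z)\in\calO_K^3$ is called \emph{non-trivial} if $xyz\neq0$, and \emph{primitive} if $x\calO_K+y\calO_K=\calO_K$.

When $2/n+1/\ell<1$, the method of Darmon and Granville~\cite{DG} shows that the primitive solutions give only finitely many ratios $x/y$. It rests on Faltings' theorem~\cite{Fa83} and gives no bound for their height. Finding such a bound is a case of the effective Mordell problem, which is open even for the Fermat curves.

Let us recall some earlier approaches. The method of Dem'janenko and Manin, made explicit in~\cite{CVV}, needs the Mordell--Weil rank to be small. So does the method of Garcia-Fritz and Pasten~\cite{GFP}, which applies to curves with many automorphisms. Alp\"oge~\cite{Al} uses modularity to obtain effective bounds for certain curves over totally real fields of odd degree. The modular method proves Fermat's Last Theorem for large prime exponents over many totally real fields~\cite{FS}, but over general number fields it depends on conjectures, as well as on conditions on $S$-unit equations~\cite{SS}.

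Here we allow $K$ to be arbitrary, and we restrict the exponents instead. Write $k=[K:\Q]$, let $\delta_K=|\mathrm{disc}(K)|^{1/k}$ be the root discriminant, and let $s\geq0$ be an integer. We say that a pair $(n,\ell)$, with $\ell$ prime, is \emph{$s$-admissible for $K$} if
\begin{equation}\label{E:adm}
\ell\leq \frac n6\qquad\text{and}\qquad \frac{n}{\varphi(n)}\geq 40k\,\frac{\log(2n\delta_K)}{\log\ell}+8s .
\end{equation}
There are infinitely many such pairs for every $K$ and $s$. For instance, if $n\geq2\delta_K$ and $n/\varphi(n)\geq160k+8s$, then every prime $\ell$ between $\sqrt n$ and $n/6$ will do. Since $\prod_p(1-1/p)^{-1}$ diverges, $n$ can be taken squarefree and coprime to any given integer.

Let $h$ denote the absolute logarithmic Weil height. Our main result is the following.

\begin{theorem}\label{T:main}
Let $K$ be a number field and let $(n,\ell)$ be $s$-admissible for $K$. Let $C\in\calO_K$ be non-zero and divisible by at most $s$ prime ideals.
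\begin{enumerate}
\item Every non-trivial primitive solution to~\eqref{E:main} satisfies $h(x/y)<\exp(n^4)$.
\item Let $M\geq n^4$ be an integer. In every non-trivial primitive solution to $x^{nM}-y^{nM}=Cz^\ell$, the ratio $x/y$ is a root of unity.
\end{enumerate}
\end{theorem}

Part~(2) is an effective counterpart of an observation of Filaseta~\cite{Fi}, who deduced from Faltings' theorem that Fermat's equation has no non-trivial solutions for all large multiples of a given exponent.

As a first application, we obtain the effective Mordell conjecture for a family of Fermat curves over any number field.

\begin{corollary}\label{C:Fermat}
Let $K$ be a number field of degree $k$, and let $m$ be a positive integer with $m/\varphi(m)\geq80k+8s$. Let $\ell\geq2m\delta_K$ be a prime and put $n=m\ell$. Let $C\in K^\times$ have non-zero valuation at no more than $s$ primes. Then every $K$-rational point of the projective curve $x^n-y^n=Cz^n$ satisfies
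\[
h(x:y:z)<\exp(n^4)+\frac{h(C)+\log2}{n}.
\]
In particular, the $K$-rational points on the Fermat curve of degree $n$ can be effectively determined.
\end{corollary}

Our second application is to a different signature over $\Z$. The equations $x^2+y^4=z^n$ and $x^2+y^6=z^n$ were treated with $\Q$-curves in~\cite{El} and~\cite{BC}. For larger even exponents we prove the following.

\begin{theorem}\label{T:other}
Let $n$ be odd and let $(n,\ell)$ be $1$-admissible for $\Q(i)$. Then all non-zero coprime integers $x,y,z$ with
\[
x^2+y^{2\ell}=z^n
\]
satisfy $\log z<2\exp(n^4)$.
\end{theorem}

These results settle the effectivity problem only for the stated exponents. Condition~\eqref{E:adm} forces $n$ to have many prime factors, so nothing is proved for prime $n$. The height bounds are also far too large for a practical search.

The proof has two steps. Put $t=x/y$, and consider covers of the projective line branched at the $n$-th roots of unity. There are $n$ branch points, while their field of definition has degree at most $k\varphi(n)$. In Section~\ref{S:tower} we use this imbalance to construct an infinite pro-$\ell$ cover, over a single number field, in which both $0$ and $t$ split completely. In Section~\ref{S:hodge} we apply the Hodge index theorem to these two fibres. It shows that the local contributions to $h(t)$ are small on average. A number of large height cannot have this property, because there are too few primes of small norm.

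The first step follows Golod and Shafarevich~\cite{GS}, and Serre's use of their inequality to build towers of curves with split points over finite fields~\cite{Se}. Infinite covers with a split rational point were studied by Frey, Kani and V\"olklein~\cite{FKV}. A comparison between the size of a geometric fundamental group and that of Galois cohomology is also the basis of Kim's method~\cite{Ki}. The second step is related to Mumford's gap principle~\cite{Mu}. The idea of applying the Hodge index theorem to Green functions supported on discs, in order to control covers of an arithmetic surface, is due to Bost~\cite{Bo}.

\section{Notation and remarks}\label{S:notation}

For a number field $E$, we write $G_E$ for its absolute Galois group. A prime $v$ of $E$ is identified with its valuation $E^\times\twoheadrightarrow\Z$, and $\Nv$ denotes its norm. For a finite set $S$ of primes, put
\[
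E(S,\ell)=\{\alpha\in E^\times/E^{\times\ell}\ :\ \ell\mid v(\alpha)\text{ for all }v\notin S\}.
\]
If $\mu_\ell\subset E$, Kummer theory identifies this group with the group of homomorphisms $G_E\to\mu_\ell$ unramified at the primes outside $S$, provided that $S$ contains the primes above $\ell$.

For a pro-$\ell$ group $\Gamma$, we denote by $\Phi(\Gamma)$ its Frattini subgroup and by $\Phi^a(\Gamma)$ the $a$-th iterate. If $I$ is the augmentation ideal of $\F_\ell[[\Gamma]]$, we put $D_j(\Gamma)=\{g:g-1\in I^j\}$. Then $D_2(\Gamma)=\Phi(\Gamma)$ and $\Phi^a(\Gamma)\subset D_{2^a}(\Gamma)$. We refer to~\cite[Chapter~7]{Ko} for this filtration.

All the results of the introduction will be deduced from the next statement.

\begin{theorem}\label{T:t}
Let $(n,\ell)$ be $s$-admissible for $K$, and let $t\in K^\times$ satisfy $t^n\neq1$. Suppose that there are at most $s$ primes $v$ of $K$ at which $v(t^n-1)$ is positive and not divisible by $\ell$. Then:
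\begin{enumerate}
\item $h(t)<\exp(n^4)$;
\item if $t=u^M$ with $u\in K$ and $M\geq n^4$, then $u$ is a root of unity.
\end{enumerate}
\end{theorem}

Until the end of Section~\ref{S:proof}, we keep the hypotheses of this theorem. We put
\[
F=K(\mu_n),\qquad L=F(\mu_\ell),\qquad d=[L:\Q],\qquad h=h(t),\qquad \rho=\frac{\log(2n\delta_K)}{\log\ell}\geq1 .
\]
Let $S$ consist of the primes of $K$ dividing $n\ell$ and of the at most $s$ exceptional primes in the theorem. We use the same letter for the primes above these in $F$ and in $L$.

If $n$ has $\omega$ distinct prime factors, then $n/\varphi(n)\leq\omega+1$. Hence~\eqref{E:adm} gives $\omega\geq39k$. Using also $d\leq k\ell\varphi(n)$, we obtain
\begin{equation}\label{E:sizes}
n\geq40!>10^{47},\qquad k\leq\log n,\qquad d\leq n^2/240 .
\end{equation}

\begin{lemma}\label{L:rank}
Put $c_1=\dim_{\F_\ell}F(S,\ell)$ and $c_2=\dim_{\F_\ell}L(S,\ell)$. Then $1+c_1\leq n/8$ and $c_2\leq n^2/48$.
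\end{lemma}

\begin{proof}
Let $r\geq3$ and $E=K(\mu_r)$. This field is totally complex, of degree $d_E\leq k\varphi(r)$. Let $T$ consist of its primes above $r$ and above at most $s'$ further primes of $K$. We claim that
\begin{equation}\label{E:rank}
1+\dim E(T,\ell)\leq\Big(3k+k\,\frac{\log(2r\delta_K)}{\log\ell}+s'\Big)\varphi(r).
\end{equation}
Let $h_E$ be the class number of $E$. By the unit theorem,
\[
\dim E(T,\ell)\leq \frac{d_E}2+|T|+\frac{\log h_E}{\log\ell}.
\]

Every ideal class contains an integral ideal of norm at most $|\mathrm{disc}(E)|^{1/2}$. Therefore
\[
h_E\leq\zeta_E(2)\,|\mathrm{disc}(E)|\leq(2\delta_E)^{d_E}.
\]
The root discriminant of a compositum is at most the product of the root discriminants, so $\delta_E\leq r\delta_K$.

Let $p^\alpha$ be a prime power exactly dividing $r$. Let $e_p$ and $f_p$ be the ramification index and residue degree of $p$ in $\Q(\mu_r)$. Then $e_p\geq\alpha$ and $p^{\alpha+f_p}\geq r$, whence
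\[
e_pf_p\geq\frac{\alpha+f_p}2\geq\frac{\log r}{2\log p}.
\]
Thus $\sum_{p\mid r}1/(e_pf_p)\leq2$, and $|T|\leq(2k+s')\varphi(r)$. Since $1+d_E/2\leq k\varphi(r)$, this proves~\eqref{E:rank}.

For $F$ we take $r=n$ and $s'=s+k$. By~\eqref{E:adm},
\[
1+c_1\leq(4k+k\rho+s)\varphi(n)\leq(5k\rho+s)\varphi(n)\leq n/8.
\]
For $L$ we take $r=\mathrm{lcm}(n,\ell)$ and $s'=s$. This gives
\[
c_2\leq(4k+k\rho+s)\,\ell\varphi(n)\leq\ell n/8\leq n^2/48.\qedhere
\]
\end{proof}

\section{A tower of covers with two split fibres}\label{S:tower}

\subsection{Basic properties}

Let $U=\PP^1\setminus\mu_n$, with coordinate $z$. The maximal pro-$\ell$ quotient $\pi$ of $\pi_1(U_{\overline F},0)$ is generated by inertia generators $x_1,\dots,x_n$, subject to the single relation $x_1\cdots x_n=1$. Let $\Delta$ be the quotient of $\pi$ by the relations $x_i^\ell=1$.

The kernel of $\pi_1(U_{\overline F},0)\to\Delta$ is normal in $\pi_1(U_F,0)$. Dividing by it, we obtain an exact sequence
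\[
1\longrightarrow\Delta\longrightarrow\Pi\longrightarrow G_F\longrightarrow1 .
\]
The point $0$ gives a section $s_0$, through which $G_F$ acts on $\Delta$. The point $t$, together with a choice of path, gives a section $s_t$. Write $s_t(\sigma)=c(\sigma)s_0(\sigma)$ with $c(\sigma)\in\Delta$. Then $\sigma\mapsto(c(\sigma),\sigma)$ is a continuous homomorphism
\[
\psi:G_F\longrightarrow\Delta\rtimes\Aut(\Delta).
\]

Since the branch points are $F$-rational, $G_F$ acts on $\Delta/D_2(\Delta)$ by the mod~$\ell$ cyclotomic character $\chi$. It acts on $D_2(\Delta)/D_3(\Delta)$ by $\chi^2$, because this group embeds in $I^2/I^3$, which is a quotient of $(I/I^2)^{\otimes2}$.

\begin{lemma}\label{L:unr}
The group $H=\psi(G_L)$ is a pro-$\ell$ group, and $\psi|_{G_L}$ is unramified outside $S$.
\end{lemma}

\begin{proof}
The group $G_L$ acts trivially on $\Delta/\Phi(\Delta)$. The automorphisms of a finitely generated pro-$\ell$ group with this property form a pro-$\ell$ group. This proves the first assertion.

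Let $v\notin S$ be a prime of $L$, let $W$ be the strict henselization of $\calO_L$ at $v$, and let $I_v$ be the absolute Galois group of its fraction field. The $n$-th roots of unity are distinct modulo $v$, and $v\nmid\ell$. By Grothendieck's specialization theorem~\cite[Exp.~XIII, \S2]{SGA}, $\pi$ maps isomorphically onto the maximal pro-$\ell$ quotient of $\pi_1(\PP^1_W\setminus\mu_n)$. This gives a retraction of the preimage of $I_v$ in $\Pi$ onto $\Delta$, and so identifies that preimage with $\Delta\times I_v$. It suffices to show that $s_0$ and $s_t$ both send $I_v$ into $1\times I_v$.

This is clear for a point that does not reduce to an element of $\mu_n$, since $W$ is simply connected. It remains to treat the case where $t\equiv b\pmod v$ for some $b\in\mu_n$. Then $v(t-b)=v(t^n-1)$ is a multiple of $\ell$, so $t-b$ is an $\ell$-th power in $W$. By Abhyankar's lemma, the map $I_v\to\pi$ defined by $t$ factors through an inertia group $\Z_\ell(1)$ at $b$, by means of the Kummer character of $t-b$. Its image in $\Delta$ is therefore trivial.
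\end{proof}

\begin{lemma}\label{L:gens}
The group $H$ is topologically generated by at most $c_2$ elements $\psi(\sigma_j)$. They can be chosen so that, with at most $c_1$ exceptions $j$,
\begin{equation}\label{E:deep}
c(\sigma_j)\in D_2(\Delta)\qquad\text{and}\qquad\sigma_j(x)x^{-1}\in D_3(\Delta)\quad\text{for all }x\in\Delta .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{L:unr} and Kummer theory, $\dim H/\Phi(H)\leq c_2$. Write $D_j=D_j(\Delta)$ and
\[
V=\Delta/D_2\ \oplus\ \Hom(\Delta/D_2,\,D_2/D_3).
\]
As a $G_F$-module, $V$ is a sum of copies of $\mu_\ell$. Since $G_L$ acts trivially on $\Delta/D_2$ and on $D_2/D_3$, the map
\[
G_L\longrightarrow V,\qquad\sigma\longmapsto\big(c(\sigma),\ x\mapsto\sigma(x)x^{-1}\big),
\]
is a homomorphism. It factors through $H/\Phi(H)$, and it is equivariant for the action of $G_F$ on $G_L$ by conjugation.

As $[L:F]$ is prime to $\ell$, the equivariant homomorphisms $G_L\to\mu_\ell$ are the Kummer characters of elements of $F^\times$. As $L/F$ is unramified outside $S$, those unramified outside $S$ come from $F(S,\ell)$. The image of $H/\Phi(H)$ in $V$ thus has dimension at most $c_1$. We extend a basis of the kernel to a basis of $H/\Phi(H)$, and lift it to $H$.
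\end{proof}

\subsection{Construction of the covers}

\begin{proposition}\label{P:tower}
For every $a\geq1$ there is a smooth projective geometrically connected curve $Y/L$ and a Galois cover $Y\to\PP^1_L$, with group $G$, such that:
\begin{enumerate}
\item the cover is unramified outside $\mu_n$;
\item all the points above $0$ and above $t$ are $L$-rational;
\item $G$ is an $\ell$-group, $\Phi^a(G)=1$ and $|G|\geq2^{2^a-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\sigma_j$ as in Lemma~\ref{L:gens}. Let $q:\Delta\to\Gamma$ be the quotient by the closed normal subgroup generated by all the elements
\[
c(\sigma_j)\qquad\text{and}\qquad\sigma_j(x_i)x_i^{-1}\quad(1\leq i\leq n-1).
\]
We have $q\circ\sigma_j=q$ for all $j$, hence $q\circ\sigma=q$ for all $\sigma\in G_L$. It follows that $q\circ c$ is a homomorphism on $G_L$. It factors through $H$ and vanishes on the generators, so it is trivial. Consequently $\delta s_0(\sigma)\mapsto q(\delta)$ defines a surjection $\pi_1(U_L,0)\to\Gamma$ that kills both $s_0(G_L)$ and $s_t(G_L)$. It is already surjective on the geometric fundamental group. The finite quotient $G=\Gamma/\Phi^a(\Gamma)$ therefore gives a cover satisfying (1) and (2), and it remains to bound $|G|$ from below.

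The group $\Gamma$ is a quotient of the free pro-$\ell$ group on $x_1,\dots,x_{n-1}$. We give a relator weight $i$ when we know that it lies in the $i$-th term $D_i$ of this free group. The $n$ relators $x_i^\ell$ have weight $2$. An index $j$ satisfying~\eqref{E:deep} contributes one relator of weight $2$ and $n-1$ of weight $3$. Any other index contributes one of weight $1$ and $n-1$ of weight $2$. By Lemma~\ref{L:rank}, the numbers $\nu_i$ of relators of weight $i$ satisfy
\[
\nu_1\leq c_1\leq\frac n8-1,\qquad\nu_2\leq n(1+c_1)+c_2\leq\frac{7n^2}{48},\qquad\nu_3\leq nc_2\leq\frac{n^3}{48}.
\]

We now apply the Golod--Shafarevich argument~\cite[\S7.7]{Ko}. Let $\Omega=\F_\ell[[\Gamma]]$, let $I$ be its augmentation ideal, and put $b_j=\dim\Omega/I^j$, with $b_j=0$ for $j\leq0$. The presentation gives an exact sequence
\[
\bigoplus_{i=1}^3(\Omega/I^{j-i})^{\nu_i}\longrightarrow(\Omega/I^{j-1})^{n-1}\longrightarrow I/I^j\longrightarrow0 .
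\]
Hence, for $j\geq1$,
\[
b_j\geq\frac{7n}8\,b_{j-1}-\frac{7n^2}{48}\,b_{j-2}-\frac{n^3}{48}\,b_{j-3}.
\]
Since $\frac78-2\cdot\frac7{48}-4\cdot\frac1{48}=\frac12$, induction gives $b_j\geq\frac n2\,b_{j-1}$. As $b_1=1$, we get $b_j\geq2^{j-1}$. Finally, $\Phi^a(\Gamma)\subset D_{2^a}(\Gamma)$, so $\Omega/I^{2^a}$ is a quotient of $\F_\ell[G]$. Thus $|G|\geq b_{2^a}\geq2^{2^a-1}$.
\end{proof}

\section{An inequality from the Hodge index theorem}\label{S:hodge}

From now on, a \emph{place} is either a prime of $L$ or one of the $d$ embeddings $\sigma:L\to\C$. Fix $a\geq1$ and put
\begin{gather*}
\eps=2a\log\ell+\log3,\\
\lambda_v=\max\big(0,\,v(t)-2a\,v(\ell)\big)\log\Nv,\qquad\lambda_\sigma=\log^+\frac1{3|\sigma(t)|}.
\end{gather*}
Comparing these terms with the local contributions to $h(1/t)=h$, we see that their sum over all places satisfies
\begin{equation}\label{E:first}
\sum_v\lambda_v\geq d(h-\eps).
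\end{equation}
The aim of this section is to bound the sum of their squares.

\begin{proposition}\label{P:hodge}
If $2^{2^a-1}\geq4d(h+1)$, then
\[
\sum_v\lambda_v^2\leq2d^2\eps\big(\eps+n(h+1)\big).
\]
\end{proposition}

We use the Hodge index theorem of Faltings and Hriljac in the following form (see~\cite{Fa84,Hr}, and~\cite{Mo} for arbitrary metrics). Let $\calY$ be a regular projective arithmetic surface over $\calO_L$ with geometrically connected generic fibre. Then a line bundle on $\calY$ with a smooth hermitian metric, of degree $0$ on the generic fibre, has self-intersection at most $0$. By continuity, the same holds for real linear combinations of total degree $0$.

\subsection{Splitting over small discs}

The next lemma is an elementary case of the estimates of Dwork and Robba~\cite{DR}.

\begin{lemma}\label{L:disc}
Let $\calO_v$ be the completion of $\calO_L$ at a prime, with uniformizer $\varpi$. Let $G$ be a finite $\ell$-group with $\Phi^a(G)=1$. Let $Z$ be a $G$-torsor over $\calO_v[[w]][1/\varpi]$ having a rational point above $w=0$. Then $Z$ becomes trivial over $\calO_v[[w']][1/\varpi]$, where $w=\ell^{2a}w'$.
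\end{lemma}

\begin{proof}
The ring $\calO_v[[w]][1/\varpi]$ is factorial, contains $\mu_\ell$, and has unit group $\varpi^\Z\times\calO_v[[w]]^\times$. The torsor $Z/\Phi(G)$ is therefore obtained by extracting $\ell$-th roots of units $f_i$. Each $f_i(0)$ is an $\ell$-th power, so we may assume that $f_i\in1+w\calO_v[[w]]$.

We have $(1+\ell^2X)^{1/\ell}\in\Z[[X]]$. Hence $Z/\Phi(G)$ becomes trivial after the substitution $w=\ell^2w_1$. Consider its section through the image of the given rational point. The preimage of this section in $Z$ is a $\Phi(G)$-torsor with a rational point above $w_1=0$. We conclude by induction on~$a$.
\end{proof}

\subsection{The arithmetic surface}

Let $Y\to\PP^1_L$ be the cover of Proposition~\ref{P:tower}, and let $D=|G|$. For $\xi\in\{0,t\}$ and a prime $v$, put
\[
i_v(\xi)=\max_{b\in\mu_n}\max\big(0,v(\xi-b)\big),\qquad\kappa_v(\xi)=i_v(\xi)+2a\,v(\ell).
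\]
Note that $i_v(0)=0$. The sections $0$ and $t$ of $\PP^1_{\calO_L}$ meet above $v$ exactly when $v(t)>0$. In that case $\kappa_v(0)=\kappa_v(t)=2a\,v(\ell)$.

We modify $\PP^1_{\calO_L}$ above each $v$ in rounds. In round $j$, for each $\xi$ with $j\leq\kappa_v(\xi)$, we blow up the point where the section $\xi$ meets the fibre. If the two points coincide, we blow up only once. Let $\calX$ be the resulting regular surface.

Put $z_\xi=z-\xi$ if $v(\xi)\geq0$, and $z_\xi=1/z-1/\xi$ otherwise. The completed local ring of $\calX$ at the point of the section $\xi$ above $v$ is
\begin{equation}\label{E:ring}
\calO_v[[z_\xi/\varpi^{\kappa_v(\xi)}]].
\end{equation}
The two sections of $\calX$ meet above $v$ with multiplicity $\max(0,v(t)-2a\,v(\ell))$.

Let $w=z_\xi/\varpi^{i_v(\xi)}$. By the choice of $i_v(\xi)$, the spectrum of $\calO_v[[w]][1/\varpi]$ maps into $U$. So Lemma~\ref{L:disc} shows that $Y$ splits completely over the fraction field of~\eqref{E:ring}. Normalization commutes with completion for excellent rings. Hence the normalization of $\calX$ in $Y$ is \'etale above both sections, and the preimage of each is a disjoint union of $D$ sections. Let $\calY$ be a resolution of this normalization that is an isomorphism over its regular locus~\cite{Li}.

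We next define the metrics. By smoothing $u\mapsto\max(-u,0)$, choose a smooth convex function $\phi:\R\to\R$ such that
\[
\phi(u)\geq\max(-u,0),\qquad\text{with equality when }|u|\geq\log2 .
\]
Fix an embedding $\sigma$, and use it to view $\xi$ as a complex number. Put
\[
r_\sigma(\xi)=\frac13\min_{b\in\mu_n}|\xi-b|,\qquad g_\xi(z)=\phi\Big(\log\frac{|z-\xi|}{r_\sigma(\xi)}\Big).
\]
Then $g_\xi$ is a non-negative Green function for $\xi$. It is supported on the closed disc $B_\xi$ of radius $2r_\sigma(\xi)$ about $\xi$. Its curvature form $\omega_\xi$ is non-negative, since $\phi$ is convex.

The disc $B_\xi$ contains no branch point, so its preimage in $Y_\sigma(\C)$ is a disjoint union of $D$ copies of it. For a point $P$ of $Y$ above $\xi$, let $g_P$ be the pull-back of $g_\xi$ on the copy containing $P$, extended by zero. We denote by $\widehat P$ the line bundle $\calO_\calY(P)$, with the smooth metrics for which its canonical section has norm $e^{-g_P}$.

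\subsection{Proof of Proposition~\ref{P:hodge}}

Throughout, $Q$ denotes a point above $0$ and $R$ a point above $t$. We compute with the formula
\begin{equation}\label{E:int}
\widehat P\cdot\widehat{P'}=\widehat{\deg}\big(\widehat P|_{P'}\big)+\sum_\sigma\int_{Y_\sigma(\C)}g_{P'}\,c_1(\widehat P).
\end{equation}
If $P\neq P'$ lie above the same point $\xi$, then the sections are disjoint and so are the supports of their Green functions. Hence $\widehat P\cdot\widehat{P'}=0$.

\smallskip
\emph{Self-intersections.} The number $\theta_\xi=\widehat P\cdot\widehat P$ can be computed on $\calX$, so it depends only on the point $\xi$ below $P$. The integrals in~\eqref{E:int} are non-negative. The restriction $\widehat P|_P$ is the normal bundle of the section. By~\eqref{E:ring}, its rational section $\partial/\partial z$ has order at least $-\kappa_v(\xi)$ at $v$. At $\sigma$ it has norm $1/r_\sigma(\xi)$. Thus
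\[
\theta_\xi\geq-\sum_{v\text{ prime}}\kappa_v(\xi)\log\Nv+\sum_\sigma\log r_\sigma(\xi).
\]
For $\xi=t$ we use the estimate
\[
\sum_{v\text{ prime}}i_v(t)\log\Nv+\sum_\sigma\log^+\frac1{3r_\sigma(t)}\leq d\sum_{b\in\mu_n}h(t-b)\leq dn(h+1).
\]
We obtain
\begin{equation}\label{E:self}
\theta_0\geq-d\eps,\qquad\theta_t\geq-d\big(\eps+n(h+1)\big).
\end{equation}

\emph{Mixed intersections.} Let $v$ be a prime with $\lambda_v>0$. The cover splits over the ring~\eqref{E:ring}. So, above $v$, each $Q$ meets exactly one $R$ and each $R$ meets exactly one $Q$. The contribution of $v$ to $\widehat Q\cdot\widehat R$ is $\lambda'_v:=\lambda_v$ for these pairs, and $0$ for the others. At the remaining primes all contributions vanish, and we put $\lambda'_v=0$.

Let $\sigma$ be an embedding. If $B_0$ and $B_t$ are disjoint, then all contributions vanish, and we put $\lambda'_\sigma=0=\lambda_\sigma$. Otherwise $B_0\cap B_t$ is connected. So each copy of $B_0$ meets exactly one copy of $B_t$, and conversely. For the corresponding pairs $(Q,R)$, the contribution of $\sigma$ is
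\[
\lambda'_\sigma=g_0(t)+\int_\C g_t\,\omega_0\ \geq\ \lambda_\sigma,
\]
and for the other pairs it is $0$.

It follows that all row sums and all column sums of the matrix $(\widehat Q\cdot\widehat R)$ are equal to $\Lambda=\sum_v\lambda'_v$. Fix a point $Q_0$ above $0$ and put $m_R=\widehat Q_0\cdot\widehat R$. Each positive $\lambda'_v$ is a summand of exactly one $m_R$. Therefore
\begin{equation}\label{E:squares}
\sum_v\lambda_v^2\leq\sum_Rm_R^2 .
\end{equation}
At most $d+dh/\log2\leq2d(h+1)\leq D/2$ places have $\lambda'_v>0$. Hence at most $D/2$ of the $m_R$ are non-zero, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{E:support}
\frac{\Lambda^2}D\leq\frac12\sum_Rm_R^2 .
\end{equation}

\emph{Conclusion.} Put $\beta_R=m_R-\Lambda/D$ and $\beta=\sum_R\beta_R^2$. Both
\[
Z_0=\widehat Q_0-\frac1D\sum_Q\widehat Q\qquad\text{and}\qquad Z_t=\sum_R\beta_R\widehat R
\]
have degree $0$ on $Y$, and
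\[
Z_0^2=\Big(1-\frac1D\Big)\theta_0,\qquad Z_t^2=\beta\,\theta_t,\qquad Z_0\cdot Z_t=\beta .
\]
By the Hodge index theorem, the intersection form is negative semi-definite on the span of $Z_0$ and $Z_t$. Together with~\eqref{E:self}, this gives
\[
\beta^2\leq Z_0^2\,Z_t^2\leq\beta\,d^2\eps\big(\eps+n(h+1)\big).
\]
On the other hand, $\beta=\sum_Rm_R^2-\Lambda^2/D\geq\frac12\sum_v\lambda_v^2$ by~\eqref{E:support} and~\eqref{E:squares}. The proposition follows.\qed

\section{Proof of Theorem~\ref{T:t}}\label{S:proof}

We may assume that $h>0$. Put $A=\max(n^4,\log h)$, and let $a$ be the least integer with $2^a\geq4A$. By~\eqref{E:sizes},
\[
2^{2^a-1}\geq e^{2A}\geq4d(h+1),
\]
so Proposition~\ref{P:hodge} applies. We also have $a\leq\log_2(8A)\leq2\log A$, and hence
\begin{equation}\label{E:eps}
\eps\leq5\log n\,\log A .
\end{equation}

\begin{lemma}\label{L:T}
Suppose that $h\geq4\eps$. Let $T>0$ be such that $\sum_{\lambda_v<T}\lambda_v\leq dh/4$. Then
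\[
T\leq\tfrac16\,n^3\log n\,\log A .
\]
\end{lemma}

\begin{proof}
By~\eqref{E:first}, the $\lambda_v$ that are at least $T$ have sum at least $dh/2$. So $\sum_v\lambda_v^2\geq Tdh/2$. Since $h\geq4\eps\geq4$, we have $\eps+n(h+1)\leq2nh$. Proposition~\ref{P:hodge} then gives $T\leq8dn\eps$, and we conclude by~\eqref{E:sizes} and~\eqref{E:eps}.
\end{proof}

\subsection{Proof of part (1)}

Suppose that $h\geq\exp(n^4)$. Then $A=\log h$, and $h\geq4\eps$ by~\eqref{E:eps}. Take $T=A/2$.

A place with $0<\lambda_v<T$ is an embedding, a prime above $\ell$, or a prime of norm less than $e^T=\sqrt h$. There are at most $3d\sqrt h$ such places. Their total contribution is at most $\frac32d\sqrt h\log h\leq dh/4$. Lemma~\ref{L:T} now gives
\[
\frac{n^4}{4\log n}\leq\frac A{\log A}\leq\frac{n^3\log n}3 .
\]
Thus $n\leq\frac43(\log n)^2$, which contradicts~\eqref{E:sizes}.

\subsection{Proof of part (2)}

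By part (1), we have $A=n^4$ and $\eps\leq20(\log n)^2$. Suppose that $u$ is not a root of unity.

Voutier~\cite{Vo} proved that an algebraic number of degree $j\geq2$ that is not a root of unity has height at least $2/(j(\log3j)^3)$. A rational number other than $0,\pm1$ has height at least $\log2$. In either case $h(u)\geq1/(14k^4)$. By~\eqref{E:sizes},
\[
h=Mh(u)\geq\frac{n^4}{14(\log n)^4}\geq4\eps .
\]

Take $T=\min(M\log2,\,h/8)$. At a prime $v\nmid\ell$, the number $\lambda_v$ is either $0$ or at least $M\log2$, because $M$ divides $v(t)$. So at most $2d$ places have $0<\lambda_v<T$, and they contribute at most $2dT\leq dh/4$. Lemma~\ref{L:T} gives
\[
\frac{n^4}{112(\log n)^4}\leq T\leq\frac23\,n^3(\log n)^2 .
\]
Thus $n\leq75(\log n)^6$, which again contradicts~\eqref{E:sizes}. This completes the proof of Theorem~\ref{T:t}.\qed

\begin{remark}
The cover $Y$ depends on $t$, but the bound in Proposition~\ref{P:hodge} involves it only through the integer $a$. This is why the result is effective, and why it does not depend on the sizes of the exceptional primes. The rapid growth of $|G|$ in Proposition~\ref{P:tower} allows us to take $a=O(\log\log h)$, whereas primes of large norm provide a gain of order $\log h$.
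\end{remark}

\section{Proof of Theorem~\ref{T:main}, Corollary~\ref{C:Fermat} and Theorem~\ref{T:other}}

\subsection{Proof of Theorem~\ref{T:main}}

Let $M\geq1$, and let $(x,y,z)$ be a non-trivial primitive solution to $x^{nM}-y^{nM}=Cz^\ell$. Put $t=(x/y)^M$, so that $t\neq0$ and $t^n\neq1$.

Let $v$ be a prime of $K$ with $v(t^n-1)>0$. Then $v(x)=v(y)$, and both vanish because the solution is primitive. Hence $v(t^n-1)=v(C)+\ell v(z)$. This is a multiple of $\ell$ unless $v$ divides $C$, so Theorem~\ref{T:t} applies. Its first part, with $M=1$, gives~(1). Its second part gives~(2).

\subsection{Proof of Corollary~\ref{C:Fermat}}

We have $m\geq6$, $2n\delta_K\leq\ell^2$ and $n/\varphi(n)\geq m/\varphi(m)$. Therefore $(n,\ell)$ is $s$-admissible for $K$.

Let $(x:y:z)$ be a $K$-rational point of the curve. If $xyz=0$, then $h(x:y)=0$. Otherwise $t=x/y$ satisfies $t^n-1=C(z/y)^n$. Since $\ell\mid n$, Theorem~\ref{T:t} gives $h(x:y)<\exp(n^4)$. In both cases the result follows from
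\[
n\,h(x:y:z)=h\big(x^n:y^n:(x^n-y^n)/C\big)\leq n\,h(x:y)+h(C)+\log2 .
\]

\subsection{Proof of Theorem~\ref{T:other}}

Reduction modulo $4$ shows that $z$ is odd. Hence $x+iy^\ell$ and $x-iy^\ell$ are coprime in $\Z[i]$. As $n$ is odd, every unit of $\Z[i]$ is an $n$-th power. We can therefore write $x+iy^\ell=\gamma^n$, where $\gamma$ is coprime to $\bar\gamma$ and $\gamma\bar\gamma=z$. Put $t=\gamma/\bar\gamma$. Then
\[
h(t)=\tfrac12\log z\qquad\text{and}\qquad t^n-1=\frac{2iy^\ell}{\bar\gamma^{\,n}}\neq0 .
\]
If $v(t^n-1)>0$, then $v(t)=0$, and so $v(\bar\gamma)=0$. Thus $v(t^n-1)=v(2)+\ell v(y)$, which is a multiple of $\ell$ unless $v$ is the prime $1+i$. Theorem~\ref{T:t}, with $K=\Q(i)$ and $s=1$, gives $\log z<2\exp(n^4)$.

\end{document}
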